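\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mT}{\mathbb{T}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}

\title{Reconstructing Norms from Weighted Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The marked length spectrum of a weighted graph on the torus is a polyhedral norm, so that no periodic graph looks Euclidean at large scale. We study the problem of reconstructing a graph from a norm, with and without periodicity.

Our main result is that, in every dimension $d$, the edges of the grid $\mZ^d$ can be weighted so that the graph distance and the Euclidean distance differ by a bounded additive error. The same precision is achieved by a graph with bounded degrees and with weights bounded away from zero and infinity. This answers a question of Burago and Ivanov, who treated the plane with a non-planar graph. For the planar grid our construction applies to every norm, and we show that integer weights force a logarithmic error.

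We also solve the periodic problem optimally. The least number of edges of a weighted toroidal graph with a given marked length spectrum is the area of an explicit lattice polygon, and the optimal graph is unique up to duality and $\Delta Y$ transformations.
\end{abstract}

\section{Introduction}\label{sec:intro}

A weighted graph $(G,w)$ cellularly embedded on the torus determines a norm $N_{G,w}$ on $\mR^2$, its \emph{marked length spectrum}. The value of this norm on an integer vector is the length of a shortest closed walk in the corresponding homotopy class. It also gives the distances in the periodic lift of $G$, up to a bounded additive error~\cite{burago}. The reconstruction problem starts from a norm and asks for a graph. Schrijver~\cite{schrijver93} solved it for integer norms and unweighted graphs. Delecroix, Ebbens, Lazarus and Yakovlev~\cite{dely} proved that the norms of weighted toroidal graphs are exactly those whose unit ball is a polygon with vertices of rational slopes. They note that their reconstruction is not of optimal size, and they expect the minimization to be hard.

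In particular, a periodic graph cannot reproduce the Euclidean distance. How well other graphs can do is a problem that goes back to Pach, Pollack and Spencer~\cite{pps}; see also Benjamini~\cite{benjamini}. Consider a weighted graph whose vertices have positions $\pi(v)\in\mR^d$, such that every point is at bounded distance from some $\pi(v)$. We say that it \emph{realizes} a norm $N$ if
\[
\sup_{u,v}\ \bigl|\dist_w(u,v)-N(\pi(v)-\pi(u))\bigr|<\infty .
\]
It is \emph{uniform} if its degrees are bounded, its weights lie in a compact subinterval of $(0,\infty)$, and unit balls contain a bounded number of vertices. Burago and Ivanov~\cite{bi} realized the Euclidean plane by a uniform graph, which is not planar, and left open the case $d\ge3$. When the graph must be the square grid and only the weights are free, one obtains the \emph{squishy grid problem}. The best construction that we know of, by Cai et al.~\cite{squishy}, has additive error $O(D^{8/9})$ at distance $D$.

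This paper has three goals. The first one is to obtain a bounded error in every dimension. Call a norm \emph{regular} if its unit sphere is $C^\infty$ with positive curvature, as is the case for the Euclidean norm.

\begin{theorem}\label{thm:main}
For every $d\ge2$, every regular norm on $\mR^d$ is realized by a uniform graph. It is also realized by the grid $\mZ^d$ with bounded non-negative weights.
\end{theorem}

Our second goal is a complete answer for the planar grid. Here no regularity is needed and the weights are explicit.

\begin{theorem}\label{thm:plane}
There is an absolute constant $C$ with the following property. For every norm $N$ on $\mR^2$, putting $\lambda=N(1,0)+N(0,1)$, the edges of the grid $\mZ^2$ have weights in $[0,\lambda]$ such that
\[
|\dist_w(u,v)-N(v-u)|\le C\lambda\qquad\text{for all } u,v\in\mZ^2 .
\]
For the Euclidean norm the weights can be chosen bounded away from zero.
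\end{theorem}

These weights cannot be rounded, however finely.

\begin{theorem}\label{thm:integer}
For every $\lambda>0$ there is $c>0$ such that, for all non-negative integer weights on the grid $\mZ^2$ and all large $R$, some vertices $u,v$ with $|u-v|\le R$ satisfy $\bigl|\dist_w(u,v)-\lambda|u-v|\bigr|\ge c\log R$.
\end{theorem}

Finally, we return to the torus. Let $N$ be a polyhedral norm on $\mR^2$ whose extremal points have rational slopes. Denote by $\mathcal E_N$ the set of primitive integer vectors on its extremal rays and by $\Delta_N$ the convex hull of $\mathcal E_N$. A graph $G$ cellularly embedded on the torus \emph{carries} $N$ if $N_{G,w}=N$ for some non-negative weights $w$.

\begin{theorem}\label{thm:torus}
A graph $G$ carries $N$ if and only if every vector of $\mathcal E_N$ is the class of a simple cycle of $G$. The least number of edges of such a graph is $\area(\Delta_N)$. The optimal graphs are related by isotopies, duality and $\Delta Y$ transformations, and their weights are positive. One of them can be computed, with its weights, in time polynomial in $\area(\Delta_N)$.
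\end{theorem}

This extends Schrijver's uniqueness theorem for kernels~\cite{schrijver92} to weighted graphs on the torus. When $\mathcal E_N$ consists of all primitive vectors of length at most $R$, the graph of~\cite{dely} has $\Theta(R^6)$ edges, whereas the optimum is at most $\pi R^2$. We minimize the number of edges exactly, and the number of vertices only within a factor $3/2$. We do not know whether Theorem~\ref{thm:main} holds for all norms when $d\ge3$, or whether the Euclidean plane is realized by a non-planar uniform graph with unit weights.

Several ideas come from earlier work. Burago and Ivanov~\cite{bi} superpose graphs whose weights depend on one coordinate, and they bound the error by Fourier analysis along an irrational rotation. We keep this framework. What is new in higher dimension is a representation of a convex function as an average of piecewise linear functions with finitely many slopes, and a way to sample that average with bounded error. Routing grid paths by ranking the antidiagonals appears in~\cite{cps}. Theorem~\ref{thm:torus} has relatives for dimers~\cite{ko} and for graphs in a disk~\cite{chentan}, which we do not use.

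\paragraph*{Organization of the paper}
Section~\ref{sec:prelim} collects the background. Theorems~\ref{thm:plane} and~\ref{thm:integer} are proved in Section~\ref{sec:plane}. Section~\ref{sec:sampling} contains the sampling result from which Theorem~\ref{thm:main} is deduced in Section~\ref{sec:higher}. Section~\ref{sec:torus}, on Theorem~\ref{thm:torus}, is independent of Sections~\ref{sec:plane}--\ref{sec:higher}.

\section{Preliminaries}\label{sec:prelim}

Graphs are undirected and weights are non-negative. An \emph{interval} of $\mZ$ is a finite set of consecutive integers. The letter $C$ denotes constants that may change from line to line.

\paragraph*{Potentials and tolls}
A \emph{potential} is a function $U$ on the vertices such that $|U(u)-U(v)|\le w(uv)$ for every edge $uv$. The length of a path is at least the variation of $U$ between its endpoints. An oriented edge is \emph{tight} if $U$ increases along it by exactly its weight.

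\begin{lemma}\label{lem:toll}
Consider a weighted graph with positions $\pi$, some of whose edges are called tolls. Assume that every path from $u$ to $v$ without tolls has length at least $N(\pi(v)-\pi(u))-C$, and that every toll $uv$ has weight at least $N(\pi(v)-\pi(u))+C$. Then the first inequality holds for all paths.
\end{lemma}
\begin{proof}
A path with $k$ tolls has $k+1$ toll-free pieces. Add up the bounds and apply the triangle inequality.
\end{proof}

\paragraph*{Norms}
The \emph{dual ball} $B^*$ of $N$ is the set of linear forms $q\le N$. If $N$ is regular, the boundary of $B^*$ is smooth with positive curvature. In the plane we write $\langle\alpha,\beta\rangle=\det(\alpha,\beta)$. Every norm on $\mR^2$ has the form
\begin{equation}\label{eq:crofton}
N(z)=\int|\langle\alpha,z\rangle|\,dt(\alpha)
\end{equation}
for a finite positive measure $t$ on the set of directions. If $N$ is polyhedral, then $t$ is supported on the extremal rays. See~\cite{schneider} for these facts.

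\paragraph*{Two classical results}
Let $X_1,\dots,X_k\subset\mR^n$ have diameter at most $\delta$. By the Shapley--Folkman lemma~\cite{schneider}, every point of the convex hull of $X_1+\dots+X_k$ is within distance $n\delta$ of this sum. By Schmidt's theorem~\cite{schmidt}, for any $n$ points of $[0,1)^2$ there is a box $[0,x)\times[0,y)$ whose number of points differs from $nxy$ by at least $c\log n$, where $c>0$ is absolute.

\paragraph*{Kernels}
Let $G$ be cellularly embedded on the torus. The function $N_{G,w}$ is a norm for positive weights~\cite{dely}, hence a seminorm for non-negative weights. For $\gamma\in\mZ^2$, let $\mu_G(\gamma)$ be the least number of intersections of $G$ with a closed curve of class $\gamma$, which may pass through vertices. The graph is a \emph{kernel} if $\mu_H\neq\mu_G$ for every proper minor $H$. Thus $G$ has a minor $K$ that is a kernel with $\mu_K=\mu_G$. We use the following results of Schrijver~\cite{schrijver92,schrijver93}.
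\begin{itemize}
\item[(K1)] A cellularly embedded graph $K$ is a kernel if and only if its medial graph is formed by simple closed curves with primitive classes $m_1,\dots,m_n$, where curves $i$ and $j$ cross exactly $|\langle m_i,m_j\rangle|$ times. In this case $\mu_K=\frac12\sum_i|\langle m_i,\cdot\rangle|$.
\item[(K2)] Two such kernels with the same function $\mu$ are related by isotopies, duality and $\Delta Y$ transformations.
\end{itemize}
Put $\Delta_G=\{\alpha\in\mR^2: |\langle\alpha,\gamma\rangle|\le\mu_G(\gamma)\text{ for all }\gamma\}$. By (K1), this is the Minkowski sum of the segments $[-m_i/2,m_i/2]$. It is a lattice polygon, and
\begin{equation}\label{eq:area}
\area(\Delta_G)=\sum_{i<j}|\langle m_i,m_j\rangle|=|E(K)|\le|E(G)|.
\end{equation}

\section{Reconstruction on the planar grid}\label{sec:plane}

Our weights are read from a sequence that follows a given distribution very evenly. Its construction borrows from Dubins~\cite{dubins} the idea of repeatedly cutting a measure at its mean.

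\begin{lemma}\label{lem:sequence}
For every probability measure $\sigma$ on $[-1,1]$ there is a sequence $(b_s)_{s\in\mZ}$ in $[-1,1]$ such that, for every interval $I$ and every $\tau\in\mR$,
\[
\Bigl|\sum_{s\in I}\Bigl(|b_s-\tau|-\int|b-\tau|\,d\sigma(b)\Bigr)\Bigr|\le96 .
\]
\end{lemma}
\begin{proof}
We build an infinite binary tree. Each node is a probability measure $\nu$, with mean $m_\nu$, supported in a closed segment $J_\nu$. The root is $\sigma$, with segment $[-1,1]$. We cut $J_\nu$ at $m_\nu$ if the depth of $\nu$ is even, and at its midpoint if the depth is odd. This gives two segments $J_L,J_R$ and a decomposition $\nu=(1-p)\nu_L+p\,\nu_R$ with children supported in them. A child with coefficient zero is taken to be the Dirac mass at the cut point. The lengths of the segments along a branch sum to at most $8$.

The indices $s=1,2,\dots$ descend the tree one after the other, and $b_s$ is the point common to the segments on the branch of $s$. At any time, let $n_\nu$ be the number of indices that have visited $\nu$, and let $E_\nu$ be the sum of $b_s-m_\nu$ over these indices. At even depth, the next index goes left if $E_\nu>0$ and right otherwise. At odd depth, it moves so as to maintain $n_R=\lfloor pn_\nu\rfloor$.

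At even depth, each increment of $E_\nu$ is at most $|J_\nu|$ in absolute value and is directed towards zero, so that $|E_\nu|\le|J_\nu|$. At every node, with $\delta=n_R-pn_\nu$, we have
\[
E_\nu=E_L+E_R+\delta(m_R-m_L).
\]
At odd depth $|\delta|\le1$, whence $|E_\nu|\le2|J_\nu|$. The same identity now gives $|\delta|(m_R-m_L)\le4|J_\nu|$ at every node.

Put $F_\nu=\int|b-\tau|\,d\nu(b)$, and let $\varphi_\nu$ be the sum of $|b_s-\tau|-F_\nu$ over the visitors of $\nu$. Then $\varphi_\nu=\varphi_L+\varphi_R+\delta(F_R-F_L)$. Since $\nu_L$ lies to the left of $\nu_R$, we have $|F_R-F_L|\le m_R-m_L$. For at least one child, $\tau$ is not interior to its segment, and for that child $\varphi=\pm E$. Hence the other child $\nu'$ satisfies
\[
|\varphi_\nu|\le|\varphi_{\nu'}|+6|J_\nu| .
\]
We iterate from the root. As $|\varphi_\nu|\le n_\nu|J_\nu|$ tends to zero along a branch, we get $|\varphi_\sigma|\le48$. This bounds the sums over $\{1,\dots,n\}$, and it remains to put $b_{1-s}=b_s$.
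\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Every direction is spanned by $(a,1-a)$ or $(-a,1-a)$ for some $a\in[0,1]$. By~\eqref{eq:crofton}, we can therefore write
\[
N(x,y)=\lambda_+N_+(x,y)+\lambda_-N_-(-x,y),\qquad N_\pm(x,y)=\int_0^1|ay-(1-a)x|\,d\rho_\pm(a),
\]
with probability measures $\rho_\pm$ and with $\lambda_++\lambda_-=\lambda$. We construct weights $w_+$ in $[0,1]$ such that, for an absolute constant $C$:
\begin{itemize}
\item[(i)] every path with displacement $z$ has length at least $N_+(z)-C$;
\item[(ii)] from any vertex and for any $z\in\mZ_{\ge0}^2$, some path made of right and up steps has displacement $z$ and length at most $N_+(z)+C$;
\item[(iii)] every path made of left and up steps, with displacement $z$, has length at most $N_+(z)+C$.
\end{itemize}
Let $w_-$ be the mirror image of the weights constructed for $N_-$, and let $w=\lambda_+w_++\lambda_-w_-$. The lower bound of the theorem follows from (i). For a displacement in the first quadrant, the upper bound follows from (ii) for $N_+$ and (iii) for $N_-$. The other quadrants are symmetric.

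The function $n(t)=N_+(t,1-t)=\int|a-t|\,d\rho_+(a)$ is convex on $[0,1]$, with $|n'|\le1$ and $n(0)+n(1)=1$. Let $\sigma$ be the distribution of $n'(t)$ for $t$ uniform in $[0,1]$, and let $(b_s)$ be given by Lemma~\ref{lem:sequence}. An edge between the antidiagonals $x+y=s$ and $x+y=s+1$ has \emph{index} $s$. We give it the weight
\[
h_s=\frac{1+b_s}2\ \text{ if it is horizontal},\qquad v_s=\frac{1-b_s}2\ \text{ if it is vertical}.
\]
For $\tau\in[-1,1]$, put
\[
\xi_s=\min(v_s,h_s-\tau)=\frac{1-\tau-|b_s-\tau|}{2}.
\]
Let $U_\tau$ be the function that vanishes at the origin and increases by $\xi_s$ along up steps of index $s$ and by $\xi_s+\tau$ along right steps of index $s$. From $h_s+v_s=1$ and $|\tau|\le1$ we get $|\xi_s|\le v_s$ and $|\xi_s+\tau|\le h_s$. So $U_\tau$ is a potential.

The average of $\xi_s$ with respect to $\sigma$ is
\[
\bar\xi(\tau)=n(0)+\int_0^1\min(0,n'(t)-\tau)\,dt=\min_{t\in[0,1]}\,(n(t)-\tau t).
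\]
By Lemma~\ref{lem:sequence}, $U_\tau$ differs by an absolute constant from the linear form $q_\tau(x,y)=\tau x+\bar\xi(\tau)(x+y)$. By convexity of $n$, we have $\max_\tau q_\tau=N_+$ on the first quadrant. On the second quadrant, $q_{-1}(x,y)=-n(1)x+n(0)y=N_+(x,y)$. This proves (i). It also proves (iii), because all left and up steps are tight for $U_{-1}$.

For (ii), let $z=(x,y)$. The path has to take one step for each of $x+y$ consecutive indices. We step right at the $x$ indices with the smallest $b_s$, and up at the others. If $\tau$ separates these two groups of values, every step is tight for $U_\tau$. The length is thus at most $q_\tau(z)+C\le N_+(z)+C$.

For the Euclidean norm, $\sigma$ is symmetric and has no atom. We may cut it into two halves of equal mass, apply Lemma~\ref{lem:sequence} to each normalized half, and interleave the two sequences. This only changes the constant. For $w_+$, we put at the odd indices the half closest to $0$, so that edges of odd index have $w_+$-weight bounded away from zero. For $w_-$, we put the positive half at the odd indices and the negative half at the even ones. The indices of an edge and of its mirror image have opposite parities if the edge is horizontal, and equal parities if it is vertical. Hence every edge of even index has $w_-$-weight at least $1/2$.
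\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integer}]
Let $R$ be a large integer, and suppose that the error is at most $\delta\le\log R$ for all pairs at distance at most $10R$. We show that $\delta\ge c\log R$. Let $D_0(i,j)$ be the distance from $(i,0)$ to $(j,R)$ inside the strip $\mZ\times[0,R]$. Put $K=\lceil\lambda\rceil$ and
\[
D(i,j)=\min_{i',j'\in\mZ}\bigl(K|i-i'|+D_0(i',j')+K|j-j'|\bigr).
\]
The matrix $D_0$ satisfies the Monge inequality, since paths in the strip with interleaved endpoints meet. So does $K|i-j|$, and min-plus products preserve this inequality. Hence
\[
\mu(i,j)=D(i,j+1)+D(i+1,j)-D(i,j)-D(i+1,j+1)
\]
is a non-negative integer.

Let $0\le i,j\le L=\lfloor R^{3/4}\rfloor$ and put $\ell=\sqrt{R^2+(i-j)^2}$. We have $D(i,j)\ge\lambda\ell-\delta$. This is clear for the terms with $|i-i'|+|j-j'|\ge2R$, and follows from the triangle inequality for the others. Conversely, a shortest path from $(i,0)$ to $(j,R)$ stays within distance $3R$ of its origin and has a subpath crossing the strip, from $(i',0)$ to $(j',R)$ say. Estimating its three pieces gives
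\[
|i-i'|+|j-j'|+\sqrt{R^2+(i'-j')^2}\le\ell+4\delta/\lambda .
\]
The convex function $u\mapsto\sqrt{R^2+u^2}$ has slope at most $1/2$ in absolute value at $u=i-j$, so that $|i-i'|+|j-j'|\le8\delta/\lambda$. It follows that
\[
D(i,j)=\lambda\ell+O(\delta)=\lambda R+\frac{\lambda(i-j)^2}{2R}+O(\delta+1).
\]
Summing, we get $\sum_{i<a,\,j<b}\mu(i,j)=\lambda ab/R+O(\delta+1)$ for $0\le a,b\le L$, where $i,j\ge0$. Place $\mu(i,j)$ points at $(i/L,j/L)$ for $0\le i,j<L$. We obtain $n\sim\lambda\sqrt R$ points, and every box $[0,x)\times[0,y)$ contains $nxy+O(\delta+1)$ of them. Schmidt's theorem concludes the proof.
\end{proof}

\section{Sampling piecewise linear functions}\label{sec:sampling}

We now need an analogue of Lemma~\ref{lem:sequence} in $m$ variables. Write $\mT^m=\mR^m/\mZ^m$ and $\ee(x)=\exp(2\pi ix)$, and let $\|x\|$ be the distance from $x$ to $\mZ$. A family $\mathcal G$ of continuous functions on $\mT^m$ is \emph{uniformly piecewise linear} if each of them is affine on the pieces of some subdivision of $[0,1]^m$ into convex polytopes, where the number of pieces and the gradients are uniformly bounded, and all facets have their normals in one finite subset of $\mZ^m$. We fix $\kappa<1$ such that
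\[
\tfrac32\kappa-1>m(1-\kappa).
\]
Note that $\kappa>2/3$.

\begin{lemma}\label{lem:fourier}
If $\mathcal G$ is uniformly piecewise linear, there are numbers $b(j)$ such that $|\widehat G(j)|\le b(j)$ for all $G\in\mathcal G$ and all $j\in\mZ^m\setminus\{0\}$, and
\[
\sum_{j\ne0}b(j)^\kappa|j|^{1-\kappa/2}<\infty .
\]
\end{lemma}
\begin{proof}
We use the classical reduction to faces by Stokes' formula. The faces of the pieces are parallel to finitely many rational subspaces. Choose an integer basis of each one, and let $\mathcal U$ be the union of these bases. We claim that a face $F$ of dimension $r$ satisfies
\[
\Bigl|\int_F\ee(-j\cdot x)\,dx\Bigr|\le C\sum\ \prod_{i=1}^r\frac1{1+|u_i\cdot j|},
\]
where the sum runs over the bases $(u_1,\dots,u_r)$ of the direction of $F$ contained in $\mathcal U$. This is clear if $j$ is orthogonal to $F$. Otherwise, choose $u\in\mathcal U$ parallel to $F$ with $|u\cdot j|\ge1$, and apply the divergence theorem to the field $\ee(-j\cdot x)u$. We gain a factor $1/|u\cdot j|$, and only the facets of $F$ that are not parallel to $u$ contribute. The claim follows by induction on $r$.

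Since $G$ is continuous, $\widehat G(j)=\widehat{\partial_aG}(j)/(2\pi ij_a)$, where $j_a$ is a coordinate of $j$ of largest absolute value. The function $\partial_aG$ is constant on each piece. We may thus take for $b(j)$ the bound of the claim for $r=m$, multiplied by $C/|j|$. For a fixed basis, the map $j\mapsto(u_i\cdot j)_i$ is injective from $\mZ^m$ to $\mZ^m$. Hence the vectors with $R\le|j|<2R$ contribute at most $CR^{1-3\kappa/2}R^{m(1-\kappa)}$ to the series. The exponent is negative, and we sum over the powers $R$ of two.
\end{proof}

This lemma is enough to sample the uniform density along an irrational rotation. Transporting the sample to another density bends the pieces, and the estimate is lost. There is however room for bending them along one direction. We therefore treat each Fourier mode of the density on its own arithmetic progression of times.

\begin{proposition}\label{prop:sampling}
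There is $\varepsilon>0$, depending only on $m$, with the following property. Let $\mathcal G$ be uniformly piecewise linear, and let $r$ be a smooth probability density on $\mT^m$ with $\|r-1\|_{C^{4m+4}}\le\varepsilon$. Then there is a sequence $(\theta_s)_{s\in\mZ}$ in $\mT^m$ such that
\[
\sup_{G\in\mathcal G}\ \sup_{I}\ \Bigl|\sum_{s\in I}\Bigl(G(\theta_s)-\int G\,r\Bigr)\Bigr|<\infty,
\]
where $I$ runs over all intervals.
\end{proposition}
\begin{proof}
Write $r(\theta)=1+\sum_{k\ne0}a_k\cos2\pi(k\cdot\theta+\phi_k)$ with $0\le a_k\le C\varepsilon|k|^{-4m-4}$. Choose powers of two $q_k\le C|k|^{m+1}$ with $\sum_k1/q_k\le1$. Going through the $q_k$ in increasing order, we can choose pairwise disjoint residue classes $S_k\subset\mZ$ of modulus $q_k$. Put $\alpha_k=q_ka_k$. For small $\varepsilon$ we have $\alpha_k\le1/2$ and $\sum_k\alpha_k^{1/2}<\infty$.

The map
\[
\theta\mapsto\theta+\frac{\alpha_k}{2\pi}\sin2\pi(k\cdot\theta+\phi_k)\,\frac{k}{|k|^2}
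\]
is a diffeomorphism of $\mT^m$ with Jacobian $1+\alpha_k\cos2\pi(k\cdot\theta+\phi_k)$. Its inverse has the form $\Phi_k(\theta)=\theta+\psi_k(k\cdot\theta)\,k/|k|^2$, where $\psi_k$ is periodic and $|\psi_k|,|\psi_k'|\le2\alpha_k$. For a vector $\omega\in\mT^m$ to be chosen later, we set
\[
\theta_s=\Phi_k(s\omega)\ \text{ if }s\in S_k,\qquad\theta_s=s\omega\ \text{ if $s$ lies in no }S_k .
\]
Let $g_k=G\circ\Phi_k-G$. Then $|g_k|\le C\alpha_k$, and a change of variables gives $\int G\,r=\int G+\sum_kq_k^{-1}\int g_k$. The sum to be estimated is therefore equal to
\begin{equation}\label{eq:three}
\sum_{s\in I}\Bigl(G(s\omega)-\int G\Bigr)+\sum_k\sum_{s\in I\cap S_k}\Bigl(g_k(s\omega)-\int g_k\Bigr)+\sum_k\Bigl(|I\cap S_k|-\frac{|I|}{q_k}\Bigr)\int g_k .
\end{equation}
The last term is bounded by $C\sum_k\alpha_k$.

To treat the others, put $E_{k,j}(u)=\ee\bigl(\psi_k(u)\,j\cdot k/|k|^2\bigr)-1$, so that
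\[
g_k(\theta)=\sum_{j\ne0}\sum_{l\in\mZ}\widehat G(j)\,\widehat{E_{k,j}}(l)\,\ee\bigl((j+lk)\cdot\theta\bigr).
\]
Let $x=\alpha_k|j|$ and $X=\max(1,x)$. We have $|E_{k,j}|\le C\min(1,x)$ and $|E_{k,j}'|\le Cx$. By Parseval's identity,
\[
\sum_l|\widehat{E_{k,j}}(l)|^2\,(1+l^2/X^2)\le C\min(1,x)^2 .
\]
Since $\kappa>2/3$, we also have $\sum_l(1+l^2/X^2)^{-\kappa/(2-\kappa)}\le CX$. H\"older's inequality gives
\[
\sum_l|\widehat{E_{k,j}}(l)|^\kappa\le C\min(1,x)^\kappa X^{1-\kappa/2}\le C\,(\alpha_k|j|)^{1-\kappa/2}.
\]
Together with Lemma~\ref{lem:fourier}, this shows that
\begin{equation}\label{eq:summable}
\sum_{j\ne0}b(j)^\kappa+\sum_{k,j,l}\bigl(b(j)\,|\widehat{E_{k,j}}(l)|\bigr)^\kappa<\infty .
\end{equation}
In particular, the above Fourier series converge absolutely.

The sum of $\ee(s\,n\cdot\omega)$ over a finite arithmetic progression of step $q$ is at most $1/\|q\,n\cdot\omega\|$ in absolute value. The first two terms of~\eqref{eq:three} are thus bounded by
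\[
\sum_{j\ne0}\frac{b(j)}{\|j\cdot\omega\|}+\sum_{\substack{k,j,l\\ j+lk\ne0}}\frac{b(j)\,|\widehat{E_{k,j}}(l)|}{\|q_k(j+lk)\cdot\omega\|},
\]
which depends neither on $G$ nor on $I$. Choose $\omega$ uniformly at random. Each denominator is uniform in $[0,1/2]$, so its $(-\kappa)$-th power has a fixed finite expectation. By~\eqref{eq:summable}, the $\kappa$-th powers of the terms of this series are almost surely summable. As $\kappa<1$, so are the terms themselves.
\end{proof}

\section{Reconstruction in any dimension}\label{sec:higher}

Let $d=m+1$. We first realize a regular norm in a narrow cone of directions, by a graph in which each edge goes from one hyperplane to the next. The edges available at a given level are described by a \emph{menu}: a finite set of pairs $(k,c)\in\mZ^m\times\mR$ with distinct $k$, where $k$ is a lateral move and $c$ is a cost. We identify a menu with the convex function $h(p)=\max(p\cdot k-c)$, the maximum being taken over its pairs.

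\begin{lemma}\label{lem:menus}
There are a positive definite quadratic form $Q$ on $\mR^m$ and constants $\eta,C_1>0$ with the following property. Let $H:\mR^m\to[0,\infty]$ be convex and smooth near $0$, with $H(p)=(1+\eta)Q(p)+O(|p|^3)$. Put $H_L(p)=L^2H(p/L)$. For every large $L$, there are a convex function $\widetilde H$ and menus $(h_s)_{s\in\mZ}$ such that:
\begin{itemize}
\item[(a)] $\widetilde H\le H_L$ on $\mR^m$, with equality near $0$;
\item[(b)] $|k|,|c|\le C_1$ for all pairs of all menus, and $|h_s-\widetilde H|\le C_1$ on $\mR^m$;
\item[(c)] the sums $\sum_{s\in I}(h_s(p)-\widetilde H(p))$ are bounded, uniformly in $p\in\mR^m$ and in the interval $I$.
\end{itemize}
\end{lemma}
\begin{proof}
With the convention $p_0=0$, put
\[
M(p)=\max_{0\le i\le m}p_i,\qquad Z(p)=\sum_{0\le i<j\le m}|p_i-p_j|,\qquad A^\pm=Z\pm M .
\]
In terms of the numbers $p_0,\dots,p_m$ sorted increasingly, $A^\pm$ is the linear form with coefficients $-m,-m+2,\dots,m-2,m\pm1$. These are non-decreasing. By the rearrangement inequality, $A^\pm$ is a maximum of finitely many linear forms with integer coefficients.

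The function $(\partial_1+\dots+\partial_m)M$ is the indicator of the complement of the negative orthant. So the operator $D=(-1)^{m+1}\partial_1\cdots\partial_m(\partial_1+\dots+\partial_m)$ sends $M$ to the Dirac mass at $0$, and
\begin{equation}\label{eq:fundamental}
f=M*Df\qquad\text{for every smooth $f$ with compact support.}
\end{equation}

Let $y$ be uniform in the box $Y=\prod_{i=1}^m[-i,i]$, and let $y_0=0$. For $i<j$, the density of $y_i-y_j$ is even and at most $1/(2j)$, with equality on $[-1,1]$. The second derivative of $t\mapsto\mathbb E|t-(y_i-y_j)|$ is twice this density. Hence the Lipschitz function
\[
H_0(p)=2\,\mathbb E\,Z(p-y)-c_0,\qquad c_0=2\,\mathbb E\,Z(-y),
\]
is at most $Q(p)=\sum_{i<j}(p_i-p_j)^2/j$, with equality on the cube $[-1/2,1/2]^m$. Fix a smooth function $\chi$ with values in $[0,1]$, supported in this cube and equal to $1$ near $0$. We define
\[
f=\chi\,(H_L-Q),\qquad\widetilde H=H_0+f .
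\]

Clearly $\widetilde H=H_L$ near $0$. Fix a large radius $R$. For large $L$ we have $H_L\ge Q$ on the ball $|p|\le R$, and so $\widetilde H\le Q+(H_L-Q)=H_L$ there. Outside this ball, convexity gives $H_L(p)\ge\frac{|p|}RQ(Rp/|p|)$. If $R$ is large enough in terms of the Lipschitz constant of $H_0$, this is at least $H_0(p)=\widetilde H(p)$. We have proved (a).

Put $r^\pm=1\pm\frac12\vol(Y)\,Df$. These functions have mean $1$ on $Y$, and~\eqref{eq:fundamental} gives
\begin{equation}\label{eq:average}
\widetilde H(p)=\mathbb E\bigl[A^+(p-y)\,r^+(y)\bigr]+\mathbb E\bigl[A^-(p-y)\,r^-(y)\bigr]-c_0 .
\end{equation}
The folding map $\Lambda:\mT^m\to Y$, with coordinates $i\,(4\|\theta_i\|-1)$, sends the uniform measure to the uniform measure. The functions $r^\pm\circ\Lambda$ are smooth, since $f$ vanishes near the boundary of $Y$. As $L\to\infty$, the function $f$ tends to $\eta\chi Q$ with all its derivatives. For small $\eta$ and large $L$, the functions $r^\pm\circ\Lambda$ are thus positive and satisfy the hypothesis of Proposition~\ref{prop:sampling}. In particular, $\widetilde H$ is convex by~\eqref{eq:average}.

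For each sign, the functions $\theta\mapsto A^\pm(p-\Lambda(\theta))$ with $p\in\mR^m$ form a uniformly piecewise linear family. Let $(\theta_s^\pm)$ be the sequence given by Proposition~\ref{prop:sampling} for this family and the density $r^\pm\circ\Lambda$. Then
\[
h_s(p)=A^+(p-\Lambda(\theta_s^+))+A^-(p-\Lambda(\theta_s^-))-c_0
\]
is a menu, and (c) holds by~\eqref{eq:average}. Finally, (b) holds because $Y$ is bounded and $A^\pm$ have finitely many slopes.
\end{proof}

\begin{proposition}\label{prop:layer}
Let $N$ be a regular norm on $\mR^d$ and let $N(f_0)=1$. There are an open cone $\Omega$ containing $f_0$, a constant $C$, and a uniform graph whose vertices form a lattice of $\mR^d$ and whose edges have bounded displacements, such that:
\begin{itemize}
\item[(i)] every path from $u$ to $v$ has length at least $N(v-u)-C$;
\item[(ii)] for every vertex $u$ and every $z\in\Omega$, some path of length at most $N(z)+C$ joins $u$ to a vertex within distance $C$ of $u+z$.
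\end{itemize}
\end{proposition}
\begin{proof}
Let $f_1,\dots,f_m$ be a basis of the tangent space to the unit sphere at $f_0$. For $x\in\mR^m$, write $x\cdot f=\sum_{i\ge1}x_if_i$. The function
\[
H(p)=1-\sup\{q(f_0): q\in B^*,\ q(f_i)=p_i\text{ for }1\le i\le m\}
\]
is convex and non-negative, and $H(0)=0$. By regularity it is smooth near $0$, with positive definite Hessian. We choose the basis so that $H=(1+\eta)Q+O(|p|^3)$, and we apply Lemma~\ref{lem:menus} with a large $L$.

The vertices are the points $x\cdot f+sLf_0$ with $(x,s)\in\mZ^m\times\mZ$. For each pair $(k,c)$ of the menu $h_s$, we join $(x,s)$ to $(x+k,s+1)$ by an edge of weight $L+c/L$. By (b), this graph is uniform. We describe a linear form $q$ by the coordinates $(p,a)$ defined by $q(f_i)=p_i/L$ and $q(f_0)=1-a/L^2$. If $q\in B^*$, then $a\ge H_L(p)$. Moreover,
\begin{equation}\label{eq:step}
q(k\cdot f+Lf_0)=L+(p\cdot k-a)/L .
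\end{equation}

For (i), choose $q\in B^*$ with $|q(v-u)|=N(v-u)$ and $q(f_0)\ge0$. Define $\sigma_s$ by $\sigma_0=0$ and $\sigma_{s+1}-\sigma_s=(h_s(p)-\widetilde H(p))/L$. By (c), $\sigma_s$ is bounded independently of $s$ and $q$. It is enough to check that $U=q-\sigma_s$ is a potential. Along an edge from level $s$ to level $s+1$, the increment of $U$ minus the weight equals, by~\eqref{eq:step},
\[
\frac{(p\cdot k-c-h_s(p))+(\widetilde H(p)-a)}{L}.
\]
Both terms of the numerator are non-positive, the second one by (a). On the other hand, since $q(f_0)\ge0$, the increment is at least $q(k\cdot f)-C_1/L$. This is bounded below independently of $L$, so it exceeds $-(L+c/L)$ when $L$ is large.

For (ii), let $O$ be a small open ball around $0$ on which $\widetilde H=H_L$ and the Hessian is positive definite. The vectors $\nabla H_L(p)\cdot f+Lf_0$ with $p\in O$ span the rays of an open cone $\Omega$ containing $f_0$. At the price of a bounded error, we may assume that
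\[
z=X\cdot f+TLf_0,\qquad X=T\,\nabla H_L(p),
\]
with $p\in O$ and $T$ a positive integer. Put $\ell=p\cdot X-TH_L(p)$. The form with coordinates $(p,H_L(p))$ belongs to $B^*$, whence $N(z)\ge TL+\ell/L$.

Let $I$ be the interval of $T$ levels starting at the level of $u$, and let $\Sigma\subset\mZ^m\times\mR$ be the Minkowski sum of the corresponding menus. Each $(k,c)\in\Sigma$ gives a path from $u$ with displacement $k\cdot f+TLf_0$ and length $TL+c/L$. The lower envelope of the convex hull of $\Sigma$ is the Legendre transform of $\sum_{s\in I}h_s$. By (c) and the convexity of $\widetilde H$, its value at $X$ is
\[
\sup_{p'}\Bigl(p'\cdot X-\sum_{s\in I}h_s(p')\Bigr)\le\sup_{p'}\bigl(p'\cdot X-T\widetilde H(p')\bigr)+C=\ell+C .
\]
By the Shapley--Folkman lemma, $\Sigma$ contains a pair $(k,c)$ with $|k-X|\le C$ and $c\le\ell+C$. The corresponding path is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
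By compactness, finitely many of the cones of Proposition~\ref{prop:layer} cover $\mR^d\setminus\{0\}$. Take the disjoint union of the corresponding graphs and of the grid $\mZ^d$, and join each vertex of these graphs to a nearest point of $\mZ^d$. The joining edges and the grid edges are tolls, with a common large weight. The resulting graph $G$ is uniform. By (i) and Lemma~\ref{lem:toll}, its distances are at least $N-C$. To go from $u$ to $v$, we pay a bounded number of tolls to enter a graph whose cone contains $\pi(v)-\pi(u)$, follow the path given by (ii), and pay a bounded number of tolls to reach $v$. So $G$ realizes $N$.

For $d=2$, the statement on the grid follows from Theorem~\ref{thm:plane}. For $d\ge3$, we draw $G$ in the grid. We may assume that $G$ has no loops or multiple edges. Assign to each vertex $v$ a box $W_v$ of bounded size, made of unit cells, that contains the cells of $v$ and of its neighbours. As $G$ is uniform, we can color its vertices with colors $0,\dots,\Lambda-1$, for some $\Lambda$, so that vertices whose boxes meet have distinct colors. Now scale all positions, boxes and weights by $\Lambda$, so that a cell becomes a block of $\Lambda^d$ grid points.

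For a vertex $v$ of color $c$, let $B_v$ be the set of grid points of $W_v$ having at least two of their first three coordinates congruent to $c$ modulo $\Lambda$. The sets $B_v$ are connected and pairwise disjoint. For an edge $uv$ whose ends have colors $c$ and $c'$, consider in the block of $u$ the segment of points with local coordinates $(c,t,c',0,\dots,0)$, for $t$ between $c$ and $c'$. It joins $B_u$ to $B_v$, and its inner points lie in no $B_{v'}$. The block and the two colors determine the edge, so these segments are disjoint.

We give weight $0$ to the grid edges inside each $B_v$, and we spread the scaled weight of $uv$ over its segment. All other grid edges are tolls, with a common large weight. Up to bounded errors at the ends, a path without tolls follows a walk of $G$ that is no longer than itself, and every walk of $G$ is followed by a path of the same length. Every grid point is a bounded number of steps away from some $B_v$. We conclude again by Lemma~\ref{lem:toll}.
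\end{proof}

\section{Smallest graphs with a given length spectrum}\label{sec:torus}

Let $\Delta$ be a lattice polygon symmetric about the origin. Cut one half of its boundary into primitive vectors $m_1,\dots,m_n$, and draw on the torus straight closed curves with these classes in general position. Since $\sum_im_i\in2\mZ^2$, the faces can be colored in black and white. Put a vertex in each black face and an edge through each crossing. By (K1), this graph is a kernel with polygon $\Delta$. The two colorings give dual graphs, which we call the \emph{straight kernels} of $\Delta$.

A \emph{packing} is a non-empty set of vertex-disjoint oriented simple cycles with a common non-zero class. Its class is the sum of the classes of its cycles, and $\overline P$ denotes the reversed packing. We write $P\prec P'$ if each oriented edge of $P'$ that belongs neither to $P$ nor to $\overline P$ can leave $P$ only to its left and can reach $P$ only from its right. This is a condition on the edges of $P'$ taken one at a time. For non-parallel classes, it says that every component of $P\cap P'$ is a crossing at which $P'$ passes from the right of $P$ to its left. In that case
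\begin{equation}\label{eq:symmetry}
P\prec P'\ \Longrightarrow\ P'\prec\overline P .
\end{equation}

\begin{lemma}\label{lem:between}
Let $P\prec P'$ be packings whose classes satisfy $\langle q,q'\rangle>0$. Let $\alpha=aq+bq'$ be an integer vector with $a,b>0$ and $a+b\le1$. Then some packing of class $\alpha$ uses only oriented edges of $P$ and $P'$.
\end{lemma}
\begin{proof}
In the universal cover, $P$ and $P'$ lift to two families of disjoint lines. Two lines from different families meet in exactly one crossing, which is a common subpath. We can thus label the crossings by $(x,y)\in\mZ^2$, so that following $P$ increases $x$ and following $P'$ increases $y$. At a crossing, either incoming edge can be continued to either outgoing edge along oriented edges of $P\cup P'$. This holds whether or not the two lines traverse their common subpath in the same direction.

The covering translation by $\gamma$ adds $(\langle\gamma,q'\rangle,\langle q,\gamma\rangle)$ to the labels, so it adds the integer $\langle\alpha,\gamma\rangle$ to $ay-bx$. For $k\in\mZ$, consider the digital line
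\[
L_k=\{(x,y)\in\mZ^2: k\le ay-bx<k+a+b\}.
\]
It has one point on each antidiagonal, and each of its points is followed in $L_k$ by its right or its upper neighbour. It therefore defines an oriented path. These paths are disjoint because $a+b\le1$, and $\gamma$ sends $L_k$ to $L_{k+\langle\alpha,\gamma\rangle}$. Their projection is a packing of class $\alpha$.
\end{proof}

\begin{lemma}\label{lem:cycles}
A straight kernel of $\Delta$ has a simple cycle $c_\alpha$ of class $\alpha$ for each primitive vector $\alpha\in\Delta$, such that $c_{-\alpha}=\overline{c_\alpha}$, and $c_\alpha\prec c_\beta$ whenever $\langle\alpha,\beta\rangle>0$.
\end{lemma}
\begin{proof}
We maintain a cyclic sequence of packings $P_0,\dots,P_{2k-1}$, whose classes $q_i\in\Delta$ have distinct directions in counterclockwise order, such that:
\begin{itemize}
\item[(1)] $P_{i+k}=\overline{P_i}$, and $P_i\prec P_j$ for $i\le j\le i+k$;
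\item[(2)] every lattice point of $\Delta$ lies in one of the triangles $(0,q_i,q_{i+1})$.
\end{itemize}

We start with the vertices of $\Delta$, in the manner of the corner matchings of dimer models~\cite{gulotta}. Let $\theta$ be a generic direction. Each black face is a convex polygon, with one top and one bottom corner with respect to $\theta$. A crossing is the top of one of its two black faces if and only if it is the bottom of the other. Going through every black face from bottom to top thus defines a packing $P_\theta$. Orient the straight curves upwards. Together they cover the two sides of every black face exactly once, so the class of $P_\theta$ is half the sum of their classes. This is the top vertex of $\Delta$. When $\theta$ turns counterclockwise by at most a half-turn, the top of each face moves along the left side of $P_\theta$ and the bottom moves along its right side. Hence (1) holds for these packings, and (2) is clear.

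Suppose that a triangle $(0,q_i,q_{i+1})$ contains a lattice point $\alpha=aq_i+bq_{i+1}$ with $a,b>0$. Choose one that maximizes $a+b$. Lemma~\ref{lem:between} gives a packing $P$ of class $\alpha$, and we insert $P$ and $\overline P$ in the sequence. If $\langle q_j,\alpha\rangle>0$, then $P_j\prec P_i$ and $P_j\prec P_{i+1}$. As $P$ only uses edges of $P_i$ and $P_{i+1}$, we get $P_j\prec P$. The other relations in (1) follow from~\eqref{eq:symmetry}. A point of the old triangle that lies in neither $(0,q_i,\alpha)$ nor $(0,\alpha,q_{i+1})$ has positive coordinates with a sum larger than $a+b$. It is thus not a lattice point, and (2) is preserved.

Each step uses a new lattice point of $\Delta$. When the process stops, every primitive $\alpha\in\Delta$ lies on the ray of some $q_i$, and we take for $c_\alpha$ a cycle of $P_i$, with opposite choices for opposite vectors.
\end{proof}

\begin{proposition}\label{prop:carry}
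If $\mathcal E_N\subset\Delta$, then the straight kernels of $\Delta$ carry $N$.
\end{proposition}
\begin{proof}
By~\eqref{eq:crofton}, we have $N=\sum_\alpha t_\alpha|\langle\alpha,\cdot\rangle|$ with $t_\alpha\ge0$, where $\alpha$ runs over $\mathcal E_N$ up to sign. Draw a closed curve $\lambda_\alpha$ alongside $c_\alpha$, on its left. Give each edge the weight
\[
w(e)=\sum_\alpha t_\alpha\,|e\cap\lambda_\alpha| .
\]
A closed walk of class $\gamma$ crosses $\lambda_\alpha$ at least $|\langle\alpha,\gamma\rangle|$ times, so that $N_{G,w}\ge N$. By Lemma~\ref{lem:cycles}, all crossings of $c_\beta$ with $\lambda_\alpha$ have the same sign, whence $w(c_\beta)=N(\beta)$ for every $\beta\in\mathcal E_N$. The unit ball of $N_{G,w}$ thus contains the extremal points of the unit ball of $N$, and $N_{G,w}\le N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Suppose that $N_{G,w}=N$ and let $\alpha\in\mathcal E_N$. Decompose a shortest closed walk of class $\alpha$ into simple cycles. Since $\alpha$ is extremal, all their classes are non-negative multiples of $\alpha$. Since $\alpha$ is primitive, one of them is $\alpha$.

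Conversely, suppose that every $\alpha\in\mathcal E_N$ is the class of a simple cycle of $G$. A curve of class $\gamma$ meets this cycle at least $|\langle\alpha,\gamma\rangle|$ times, so $\Delta_N\subset\Delta_G$. Let $K$ be a minor of $G$ that is a kernel with $\mu_K=\mu_G$. Duality commutes with $\Delta Y$ transformations. By (K2), $K$ is therefore obtained from one of the two straight kernels of $\Delta_G$ by isotopies and $\Delta Y$ transformations.

These transformations preserve the property of carrying $N$. A star with legs $a,b,c$ is replaced by a triangle with sides $a+b$, $b+c$, $c+a$. For the reverse move, we first lower each side to at most the sum of the other two and then solve for $a,b,c$. By Proposition~\ref{prop:carry}, $K$ carries $N$. So does $G$: give weight $0$ to the contracted edges and a large weight to the deleted ones.

If $G$ carries $N$, then~\eqref{eq:area} gives
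\[
|E(G)|\ge\area(\Delta_G)\ge\area(\Delta_N).
\]
Equality holds exactly when $G$ is a kernel with polygon $\Delta_N$. Such kernels exist, they carry $N$, and they are related as claimed by (K2). Their weights are positive. Indeed, an edge of weight $0$ that is not a loop could be contracted, a contractible loop could be removed with the disk it bounds, and a non-contractible loop of weight $0$ is impossible since $N$ is a norm.

The straight kernel of $\Delta_N$ has $\area(\Delta_N)$ edges, and $\Delta_N$ has $O(\area(\Delta_N))$ lattice points by Pick's formula. The constructions of Lemma~\ref{lem:cycles} and Proposition~\ref{prop:carry} thus take a number of arithmetic operations polynomial in $\area(\Delta_N)$.
\end{proof}

We end with the number of vertices. By (K1), the faces of a kernel have degree at least three. Euler's formula then shows that a graph carrying $N$ has at least $\area(\Delta_N)/3$ vertices. The two straight kernels of $\Delta_N$ have $\area(\Delta_N)$ vertices in total, so one of them is within a factor $3/2$ of the minimum.

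\end{document}
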